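\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage[unicode,pdfborder={0 0 0},final]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\newcommand{\ci}{\mathcal{C}^{\infty}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
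\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title[Smooth subvarieties with prescribed position and real locus]{On smooth subvarieties with prescribed position and prescribed real locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety in characteristic $0$. We show that the integral Chow groups of $X$ are generated by cycles induced from linear subspaces of quadrics. Below the middle dimension, we deduce a moving lemma in which all subvarieties are smooth and all intersections are transverse. This solves Kleiman's strong smoothing problem with integral coefficients in that range. Over $\R$ and in the same range, we prove that bordism is the only obstruction to approximating a submanifold of $X(\R)$ by real loci of everywhere smooth subvarieties, whose class in the Chow group modulo $2$ may moreover be prescribed.
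\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension $c+d$ over a field of characteristic~$0$. If $d<c$, Koll\'ar and Voisin \cite{KV} have proven that the smooth $d$-dimensional subvarieties of $X$ generate $\CH_d(X)$. The theme of this article is that these smooth subvarieties are as flexible as differential topology suggests. They can be made transverse to any given morphism (Theorem \ref{A}). Over $\R$, their real loci are constrained by nothing but bordism (Theorem \ref{D}). The first of these results comes from a description of algebraic cycles which is valid for all $c$ and $d$ (Theorems \ref{B} and \ref{C}).

\subsection{A smooth moving lemma}
\label{intromoving}

Chow's moving lemma makes intersections proper, at the price of introducing singular subvarieties. Kleiman \cite{Kleiman} studied the \textit{strong smoothing problem}: is a cycle rationally equivalent to a combination of smooth subvarieties that meet finitely many given smooth subvarieties transversally? He proved that it is with rational coefficients, when $d\leq c+1$.

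With integral coefficients, smooth representatives were obtained for $d<c$ and $d\leq 3$ by Hironaka \cite{Hironaka}, and for all $d<c$ by Koll\'ar and Voisin \cite[Theorem~1.2]{KV} (see \cite{Bourbaki} for a survey and \cite{Huang} for an extension to algebraic cobordism). As explained at the end of \cite[\S 1]{KV}, their method gives proper intersections, but it gives transversality only on abelian varieties. We obtain it in general.

\begin{thm}[Theorem \ref{moving}]
\label{A}
Let $X$ be a smooth projective variety of dimension $c+d$ over a field of characteristic $0$, and let $v_i:V_i\to X$ be finitely many morphisms from smooth varieties. If $d<c$, then $\CH_d(X)$ is generated by classes of smooth closed subvarieties of $X$ that are transverse to all the $v_i$.
\end{thm}

The inequality $d<c$ cannot be replaced with $d\leq c$, even if there are no $v_i$ \cite[Theorem 0.3]{Benoist}.

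\subsection{Cycles and quadrics}
\label{introquadrics}

Kleiman moves Chern classes by pulling them back from Grassmannians, where a transitive group action is available. This is why he needs denominators: Chern classes do not generate the integral Chow ring. Our second theorem says that quadrics supply all that is missing.

A \textit{tower} over $X$ is a finite composition $A\to X$ of Grassmann bundles of vector bundles. For $r\geq 1$, let $Q_r\subset\bP^{2r+1}$ be the quadric $\{\sum_{i=0}^r x_i\xi_i=0\}$ and let $\Lambda_r\subset Q_r$ be the linear subspace $\{x_0=\dots=x_r=0\}$.

\begin{thm}[Theorem \ref{quadric}]
\label{B}
Let $X$ be a smooth projective variety over a field of characteristic $0$. The group $\CH_*(X)$ is generated by the classes $\pi_*f^*[\Lambda_r]$, where $\pi:A\to X$ is a tower and $f:A\to Q_r$ is a morphism.
\end{thm}

The closest earlier statement is \cite[Theorem 1.6]{KV}, by which every cycle is a \textit{flat} push-forward of products of divisors. The flat morphisms that occur there have singular fibers, over which one has no control, and this is what stands in the way of transversality. In Theorem \ref{B} the morphism $\pi$ is smooth, and $\Lambda_r$ can be moved by the orthogonal group.

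Theorem \ref{B} is deduced from a statement about subvarieties.

\begin{thm}[Theorem \ref{component}]
\label{C}
Let $X$ be as in Theorem \ref{B} and let $Z\subset X$ be an integral closed subvariety. There exist a tower $A\to X$ and a smooth subvariety $W\subset A$, of some codimension $r$, which is mapped birationally onto $Z$ and is a connected component of the zero scheme of $r$ sections of a line bundle on $A$.
\end{thm}

Let us outline the proofs. By a resolution theorem of Koll\'ar and Voisin, a birational model of $Z$ can be reached from $X$ by alternately forming projective bundles and taking zero loci. One would like to merge all the projective bundles into one tower, and all the equations into one system. The difficulty is that the bundles and the sections used at a given step live only on the previous zero locus, and do not extend to the ambient variety. We show that they do extend once the zero locus has been lifted to a well-chosen tower, in which its normal bundle is very negative. This proves Theorem \ref{C}. The function equal to $0$ on $W$ and to $1$ on the other components extends in the same way. The fact that it is idempotent is a quadratic equation, from which Theorem \ref{B} results.

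On affine varieties, the use of idempotents to produce maps to quadrics is familiar from the theory of Euler class groups (see \cite{AF}). Zero loci of sections that do not extend to the ambient variety are studied in \cite{GvG} under the name of generalized complete intersections.

\subsection{Algebraic approximation}
\label{introreal}

Assume now that $X$ is defined over $\R$, and let $\cl_{\R}:\CH_d(X)\to H_d(X(\R),\Z/2)$ be the Borel--Haefliger map \cite{BH}. Inside the unoriented bordism group $MO_d(X(\R))$, let $MO_d^{\alg}(X(\R))$ be the subgroup of classes of maps $W(\R)\to X(\R)$ induced by morphisms $W\to X$, with $W$ smooth and projective of dimension $d$.

Let $j:M\hookrightarrow X(\R)$ be a compact $\ci$ submanifold of dimension $d$. If $M$ is approximated by real loci of smooth subvarieties, then $[j]\in MO_d^{\alg}(X(\R))$. For $d<c$, Benoist has proven a converse in which the subvarieties are smooth only along their real loci \cite[Theorem 0.6]{Benoist}. He could make them smooth everywhere when $d\leq 3$ \cite[Theorem 5.1]{Benoist}, and he left open whether this restriction is needed \cite[Remarks~5.3~(i)]{Benoist}. We show that it is not, and we control the cycle class as well.

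\begin{thm}[Theorem \ref{real}]
\label{D}
Let $X$ be a smooth projective variety of dimension $c+d$ over $\R$, with $d<c$. Let $j:M\hookrightarrow X(\R)$ be a compact $\ci$ submanifold of dimension $d$ and let $z\in\CH_d(X)$. The following assertions are equivalent.
\begin{enumerate}[(i)]
\item One has $[j]\in MO_d^{\alg}(X(\R))$ and $\cl_{\R}(z)=j_*[M]$.
\item Every neighbourhood of $j$ in $\ci(M,X(\R))$ contains an embedding with image $Y(\R)$, where $Y\subset X$ is a smooth closed $d$-dimensional subvariety such that $[Y]=z$ in $\CH_d(X)/2$.
\end{enumerate}
In (ii), one may require $Y$ to be transverse to finitely many given morphisms from smooth varieties.
\end{thm}

The case where $M$ is empty has the following consequence. It is the smooth version of \cite[Theorem 0.4]{Benoist}.

\begin{cor}[Corollary \ref{kernel}]
\label{E}
If $d<c$, the kernel of $\cl_{\R}$ on $\CH_d(X)$ is generated by classes of smooth closed subvarieties of $X$ without real points.
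\end{cor}

Both statements fail for $d=c$, for infinitely many values of $c$, by \cite[Theorems 0.5 and 5.2]{Benoist}.

The proofs in \cite{Benoist} start from a singular approximation and improve it by linkage, which creates complex singular points as soon as $d\geq 4$. We proceed differently. We construct a smooth variety $T$, flat over $X$, and an algebraic vector bundle on $T$ having a $\ci$ section over $T(\R)$ whose zero set is a lift of $M$. A general algebraic approximation of this section then has a smooth zero scheme, which embeds in $X$. The variety $T$ is obtained by a single blow-up, designed so that the obstruction to finding the $\ci$ section is an ordinary bordism class of $X(\R)$.

\subsection{Structure of the article}

Section \ref{seccomp} contains the extension results and the proof of Theorem \ref{C}. Theorem \ref{B} is proven in \S\ref{secquad} and Theorem \ref{A} in \S\ref{secmov}. Real varieties are the subject of \S\ref{secreal}. Two results of \cite{KV} are used without proof; they are stated as Theorems \ref{KVcbs} and \ref{KVflat}. We obtain no smoothing result when $d\geq c$, and we do not settle \cite[Question 1.11]{KV} (see Remark \ref{remKV}).

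\subsection{Notation and conventions}

We work over a field $k$ of characteristic $0$, equal to $\R$ in \S\ref{secreal}. The variety $X$ is smooth and projective of dimension $n$, and we assume it connected, as we may. A general element of a variety is a $k$-point of a suitable dense open subset. We write $\bP(E)$ for the bundle of lines in a vector bundle~$E$, and $Z(s)$ for the zero scheme of a section $s$. Vector bundles are often denoted by the same symbol as their pull-backs.

Two morphisms $T\to X$ and $V\to X$ from smooth varieties are \textit{transverse} if the images of their differentials span the tangent space of $X$, at every geometric point of $T\times_XV$. It is equivalent that $T\times_XV$ be smooth of the expected dimension. We replace a finite collection of morphisms $V_i\to X$ with their disjoint union $v:V\to X$, so that $V$ need not be equidimensional.

\section{Components of zero loci}
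\label{seccomp}

Let $A$ be a connected smooth projective variety. We say that a connected smooth closed subvariety $Y\subset A$ of codimension $e$ is a \textit{bundle component} of $A$ if it is an open and closed subscheme of $Z(s)$, for some section $s$ of a vector bundle of rank $e$ on $A$. Nothing is assumed about the other components of $Z(s)$. A \textit{refinement} of a bundle component $Y\subset A$ is a tower $A'\to A$, together with a lift $Y\hookrightarrow A'$ of the inclusion whose image is a bundle component of $A'$.

We show that sections (\S\ref{parsections}) and vector bundles (\S\ref{parbundles}) extend from $Y$ to a refinement, and we deduce Theorem \ref{C} in \S\ref{parcomponent}.

\subsection{Extending sections}
\label{parsections}

Assertion (iii) below will be used only in \S\ref{secquad}.

\begin{prop}
\label{key}
Let $Y\subset A$ be a bundle component and let $M$ be a vector bundle on $A$. There exist a projective bundle $A'\to A$, line bundles $L$ and $L_1$ on $A'$, and sections $y_1,\dots,y_r\in H^0(A',L_1)$ with $r\geq 1$, such that the following holds.
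\begin{enumerate}[(i)]
\item The inclusion $Y\subset A$ lifts to an embedding $Y\hookrightarrow A'$ of codimension $r$, whose image is a connected component of $Z(y_1,\dots,y_r)$.
\item One has $L|_Y\simeq\cO_Y$, and the restriction map $H^0(A',M\otimes L)\to H^0(Y,M|_Y)$ is surjective.
\item There exist $a,b\in H^0(A',L)$ and $t_1,\dots,t_r\in H^0(A',L^{2}\otimes L_1^{-1})$ such that
$$ab+\sum_{i=1}^r y_it_i=0,\qquad Z(a,y_1,\dots,y_r)=Y,\qquad Z(a,b,y_1,\dots,y_r)=\varnothing.$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be a vector bundle of rank $e$ and let $s$ be a section of $E$ exhibiting $Y$ as a bundle component. Fix a very ample line bundle $\cO_A(1)$. Choose $m\geq 1$ such that $E(m)$ is globally generated and such that
\begin{equation}
\label{vanishing}
H^q\big(A,(M\oplus\cO_A)\otimes\textstyle\bigwedge^pE^{\vee}(t)\big)=0\quad\text{for all }q>0,\ p\geq 0,\ t\geq m.
\end{equation}
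Choose a surjection $\nu:\cO_A(-m)^{\oplus r}\to E$ with $r\geq 1$, and define a vector bundle $\cE$ by the exact sequence
\begin{equation}
\label{defE}
0\to\cE\to\cO_A\oplus\cO_A(-m)^{\oplus r}\xrightarrow{(s,-\nu)}E\to 0.
\end{equation}
Set $A':=\bP(\cE)$ and $H:=\cO_{\bP(\cE)}(1)$. The inclusion $H^{-1}\to\cO\oplus\cO(-m)^{\oplus r}$ has components $y_0\in H^0(A',H)$ and $y=(y_1,\dots,y_r)$, where the $y_i$ are sections of $L_1:=H(-m)$. In $\bP(\cO_A\oplus\cO_A(-m)^{\oplus r})$, the variety $A'$ has equation $y_0s=\nu(y)$, and the equation $y=0$ defines a section over $A$ on which $y_0$ does not vanish. Therefore $Z(y)\subset A'$ is mapped isomorphically onto $Z(s)$, and $y_0$ trivializes $H|_{Z(y)}$. As $\dim A'=\dim A+r-e$, assertion (i) follows.

\smallskip

Let $K$ be the Koszul complex of $s$, with $\bigwedge^pE^{\vee}$ in degree $-p$. Consider the graded algebra $\cS:=\Sym(\cO_A\oplus\cO_A(m)^{\oplus r})$, and the Koszul algebra $\cK:=\bigwedge^{\bullet}E^{\vee}\otimes\cS$ of the map $E^{\vee}\to\cS_1$ dual to $(s,-\nu)$. Its part $\cK_l$ of weight $l$ has $\bigwedge^pE^{\vee}\otimes\cS_{l-p}$ in degree~$-p$. There are two morphisms of sheaves of differential graded algebras
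$$\Sym(\cE^{\vee})\longleftarrow\cK\longrightarrow K.$$
The first one is a quasi-isomorphism, by exactness of (\ref{defE}). The second one is induced by the projection $\cS_1\to\cO_A$; it sets $y_0=1$ and $y=0$. For every vector bundle $M'$ on $A$ and every $l\geq 0$, we get a map
$$\rho_l:H^0(A',M'\otimes H^l)=\bH^0(A,M'\otimes\cK_l)\to\bH^0(A,M'\otimes K).$$
The image of $\rho_l(u)$ in $H^0(Z(s),M'|_{Z(s)})$ is the restriction of $u/y_0^l$ to $Z(y)$. When $M'=\cO_A$, the maps $\rho_l$ are compatible with products, and $\rho_1(y_0)=1$.

Suppose that $l\geq e$ and that $M'$ is $M$ or $\cO_A$. The morphism $\cK_l\to K$ is surjective. Its kernel $\cN_l$ is concentrated in degrees $\leq 0$, and its terms are direct sums of bundles $\bigwedge^pE^{\vee}(im)$ with $i\geq 1$. It follows from (\ref{vanishing}) that $\bH^1(A,M'\otimes\cN_l)=0$, and that $\bH^0(A,M'\otimes\cN_l)$ is a quotient of $H^0(A,M'\otimes\cN_l^0)$. The sheaf $\cN^0_l$ is the sum of the summands of $\cS_l$ indexed by the monomials other than $y_0^l$. We deduce:
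\begin{equation}
\label{rho}
\rho_l\text{ is onto, and its kernel is contained in }\sum_{i=1}^r y_i\cdot H^0\big(A',M'\otimes H^{l-1}(m)\big).
\end{equation}

Let $U$ and $U'$ be the complements in $A$ of $Z(s)\setminus Y$ and of $Y$. They cover $A$, and $K$ is acyclic on $U\cap U'$. Hence
\begin{equation}
\label{MV}
\bH^0(A,M'\otimes K)=\bH^0(U,M'\otimes K)\times\bH^0(U',M'\otimes K),
\end{equation}
and this is a product of rings if $M'=\cO_A$. On $U$, the section $s$ is regular, so the first factor is $H^0(Y,M'|_Y)$. Set $l:=e+1$ and $L:=H^l$. Assertion (ii) now follows from (\ref{rho}).

To prove (iii), take $M'=\cO_A$. By (\ref{rho}), there exists $a\in H^0(A',L)$ such that $\rho_l(a)=(0,1)$ in the decomposition (\ref{MV}). Set $b:=y_0^l-a$, so that $\rho_l(b)=(1,0)$. Then $\rho_{2l}(ab)=0$, and (\ref{rho}) applied with $2l$ provides the sections $t_i$. The restriction of $a/y_0^l$ to $Z(y)$ equals $0$ on $Y$ and $1$ on the other components, hence $Z(a,y)=Y$. Finally, $a+b=y_0^l$ has no zero on $Z(y)$.
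\end{proof}

\begin{cor}
\label{iterate}
Let $Y\subset A$ be a bundle component, let $G\to A$ be a Grassmann bundle, and set $G_Y:=G\times_AY$. Let $Y'\subset G_Y$ be a bundle component, defined by a section $u$ of $M|_{G_Y}$ for some vector bundle $M$ on $G$. Then there is a projective bundle $G'\to G$ to which $Y'$ lifts as a bundle component.
\end{cor}

\begin{proof}
Apply Proposition \ref{key} to the bundle component $G_Y\subset G$ and to $M$. Let $G'\to G$ be the resulting projective bundle, and let $u'\in H^0(G',M\otimes L)$ extend $u$. Then $Y'$ has codimension $r+\rk(M)$ in $G'$, and it is a connected component of $Z(y_1,\dots,y_r,u')$.
\end{proof}

\subsection{Extending vector bundles}
\label{parbundles}

The next lemma is a form of Thomason's remark that, when $V$ is a direct summand of an object of a triangulated subcategory, $V\oplus V[1]$ belongs to this subcategory (see \cite[\S 5]{TT}). Given a very ample line bundle $\cO_Y(1)$ on a variety $Y$, we call \textit{split} a finite direct sum of line bundles $\cO_Y(i)$.

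\begin{lem}
\label{thomason}
Let $V$ be a vector bundle on a smooth projective variety $Y$. There exist a vector bundle $V'$ and a bounded complex $C$ of split bundles on $Y$ such that $\mathcal{H}^0(C)\simeq V\oplus V'$ and $\mathcal{H}^i(C)=0$ for $i\neq 0$.
\end{lem}

\begin{proof}
Set $N:=\dim(Y)+2$. Choose exact sequences of vector bundles
\begin{gather*}
0\to B\to P^{-N}\to\dots\to P^0\to V\to 0,\\
0\to B\to R^{-N}\to\dots\to R^{-1}\to V'\to 0,
\end{gather*}
in which the $P^i$ and the $R^i$ are split; the second one is obtained by dualizing a resolution of $B^{\vee}$. As $\Ext^{N+1}(V,B)=0$, the complex $P$ is isomorphic to $V\oplus B[N]$ in the derived category. There is also a distinguished triangle $B[N]\to R\to V'[1]$. The composition $\theta:P\to B[N]\to R$ therefore has cone $(V\oplus V')[1]$.

It remains to realize $\theta$ by a morphism of complexes. Let $x_0,\dots,x_p$ be a basis of $H^0(Y,\cO_Y(1))$. Let $C_q$ be the Koszul complex of $x_0^q,\dots,x_p^q$, with its last term $\cO_Y$ removed, placed in degrees $\leq 0$. It is a finite resolution of $\cO_Y$ by split bundles. The direct limit over $q$ of the complexes $\Hom^{\bullet}(P\otimes C_q,R)$ is the \v{C}ech complex of $P^{\vee}\otimes R$ for the affine covering by the $\{x_i\neq0\}$. Consequently, for some $q$, the morphism $\theta$ is represented by a morphism of complexes $P\otimes C_q\to R$. Take for $C$ its cone, shifted by $-1$.
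\end{proof}

\begin{prop}
\label{bundles}
Let $Y\subset A$ be a bundle component. Every vector bundle on $Y$ is the restriction of a vector bundle on some refinement of $Y\subset A$.
\end{prop}

\begin{proof}
In this proof we replace $A$ with a refinement finitely many times. A bundle that extends to $A$ still extends after such a replacement. We first establish two stability properties.

\smallskip

(a) \textit{Let $0\to V_0\to V_1\to V_2\to 0$ be an exact sequence of vector bundles on $Y$. If $V_1$ and one of $V_0$, $V_2$ extend to $A$, the other one extends to a refinement.}

By duality, we may suppose that $V_1$ and $V_2$ extend, and we fix extensions. Let $G\to A$ be the Grassmann bundle of subspaces of $V_1$ of dimension $\rk(V_0)$, with tautological subbundle $S$. On $G_Y$, the composition $S\to V_1\to V_2$ is a section of $S^{\vee}\otimes V_2$. Its zero scheme is the section of $G_Y\to Y$ defined by $V_0$, and it has codimension $\rk(S^{\vee}\otimes V_2)$. Corollary \ref{iterate} gives a refinement, on which $S$ is an extension of $V_0$.

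\smallskip

(b) \textit{If $V\oplus V'$ extends to $A$, then $V$ extends to a refinement.}

Let $V_1$ be an extension of $V\oplus V'$, and let $G\to A$ be the Grassmann bundle of subspaces of $V_1$ of dimension $\rk(V)$. The projector of $V\oplus V'$ onto $V$ induces a morphism $u:S\to V_1/S$ on $G_Y$. On the open subset of $G_Y$ where $S$ is the graph of a morphism $\psi:V\to V'$, the morphism $u$ is identified with $-\psi$. The section of $G_Y\to Y$ defined by $V$ is thus an open and closed subscheme of $Z(u)$, of codimension $\rk(S^{\vee}\otimes V_1/S)$. We conclude by Corollary \ref{iterate} again.

\smallskip

Now let $V$ be any vector bundle on $Y$. Let $\cO_Y(1)$ be the restriction of a very ample line bundle on $A$, so that split bundles extend. Let $V'$ and $C$ be as in Lemma~\ref{thomason}, and let $Z^i$ and $B^i$ be the kernel of $C^i\to C^{i+1}$ and the image of $C^{i-1}\to C^i$. We have exact sequences
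\begin{alignat*}{2}
&0\to Z^i\to C^i\to Z^{i+1}\to 0&&\qquad(i\geq 0),\\
&0\to B^0\to Z^0\to V\oplus V'\to 0,&&\\
&0\to B^i\to C^i\to B^{i+1}\to 0&&\qquad(i<0).
\end{alignat*}
As $C$ is bounded, descending induction shows that all the sheaves appearing here are locally free. Using (a), we extend the $Z^i$ for $i\geq0$ by descending induction, then the $B^i$ for $i\leq 0$ by ascending induction, and then $V\oplus V'$. By (b), the bundle $V$ extends to a refinement.
\end{proof}

\subsection{Subvarieties as images of bundle components}
\label{parcomponent}

We use the following resolution theorem \cite[Theorem 1.9 and Corollary 1.10]{KV}. In its statement, a \textit{smooth bundle section} is a smooth subscheme of pure codimension $e$ which is the zero scheme of a section of a vector bundle of rank $e$.

\begin{thm}[Koll\'ar--Voisin]
\label{KVcbs}
Let $Z\subset Y_0$ be connected smooth projective varieties with $4\dim(Z)<\dim(Y_0)$. There exist a sequence $Y_N\to\dots\to Y_0$ of blow-ups of smooth bundle sections, and a connected component $W$ of a smooth bundle section of $Y_N$, such that $W$ is mapped birationally onto $Z$.
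\end{thm}

\begin{thm}
\label{component}
Let $Z\subset X$ be an integral closed subvariety. There exist a tower $A\to X$ and a bundle component $W\subset A$ which is mapped birationally onto $Z$. One may arrange that $W$ be defined by sections of a single line bundle.
\end{thm}

\begin{proof}
Embed a resolution of singularities of $Z$ in $Y_0:=X\times\bP^p$ over $X$, with $p$ large, and apply Theorem \ref{KVcbs}. We show by induction on $i$ that $Y_i$ can be embedded over $X$ as a bundle component of a tower $A_i\to X$. For $i=0$, take $A_0=Y_0$.

Let $Y_{i+1}$ be the blow-up of $Z(s)\subset Y_i$, where $s$ is a regular section of a vector bundle $E$. By Proposition \ref{bundles}, we may suppose that $E$ extends to $A_i$. Let $G\to A_i$ be the projective bundle of such an extension. In $G_{Y_i}$, the blow-up $Y_{i+1}$ is the zero scheme of the section of $E/\cO(-1)$ induced by $s$, and it has codimension $\rk(E)-1$. Corollary \ref{iterate} provides $A_{i+1}$.

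In the same way, we may suppose that the vector bundle defining $W\subset Y_N$ extends to $A_N$, and we apply Corollary \ref{iterate} with $G=A_N$. The last assertion follows from Proposition \ref{key} (i).
\end{proof}

\section{Isotropic lines}
\label{secquad}

We attach a cycle class to an isotropic line in a hyperbolic bundle (\S\ref{parlambda}). Bundle components have classes of this kind, and such classes can be expressed by means of the constant quadrics $Q_r$ (\S\ref{parquadric}).

\subsection{The class of an isotropic line}
\label{parlambda}

Let $B$ be a connected smooth projective variety and let $F$ be a vector bundle of rank $r+1\geq 2$ on $B$. Endow $F\oplus F^{\vee}$ with the quadratic form $(x,\xi)\mapsto\xi(x)$, and let $Q(F)\subset\bP(F\oplus F^{\vee})$ be the associated quadric bundle. It is smooth over $B$, and it contains $\bP(F^{\vee})$ with codimension $r$. An isotropic line subbundle $\ell\subset F\oplus F^{\vee}$ is the same thing as a section $\sigma:B\to Q(F)$. We set
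$$\lambda(F,\ell):=\sigma^*[\bP(F^{\vee})]\in\CH^r(B).$$
This class is compatible with pull-backs. The scheme $\sigma^{-1}(\bP(F^{\vee}))$ is the zero scheme of the projection $\ell\to F$. Hence, by \cite[Proposition 7.1]{Fulton}:
\begin{equation}
\label{transversal}
\text{if }Z(\ell\to F)\text{ is smooth of codimension }r,\text{ then }\lambda(F,\ell)=[Z(\ell\to F)].
\end{equation}

\begin{lem}
\label{enlarge}
Let $\nu:F_1\to F$ be a surjection of vector bundles. There exist a projective bundle $p:B_1\to B$ and an isotropic line subbundle $\ell_1\subset p^*(F_1\oplus F_1^{\vee})$ such that $p_*\lambda(p^*F_1,\ell_1)=\lambda(F,\ell)$.
\end{lem}

\begin{proof}
View $F^{\vee}$ as a subbundle of $F_1^{\vee}$. Let $J\subset F_1\oplus F^{\vee}$ be the inverse image of $\ell$ by $(\nu,\mathrm{Id}):F_1\oplus F^{\vee}\to F\oplus F^{\vee}$. It is an isotropic subbundle of $F_1\oplus F_1^{\vee}$, of rank $1+\rk(F_1)-\rk(F)$. Set $B_1:=\bP(J)$ and $\ell_1:=\cO(-1)$.

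Both sides of the desired equality are compatible with base change. We may thus replace $B$ with $Q(F)$ and $\ell$ with the tautological line, so that $Z(\ell\to F)$ is smooth of codimension $r$. A line subbundle of $J$ is contained in $F^{\vee}$ if and only if $\ell\subset F^{\vee}$ and this line subbundle is $\ell$. This holds over any $B$-scheme, so $p$ maps $Z(\ell_1\to F_1)$ isomorphically onto $Z(\ell\to F)$. In particular $Z(\ell_1\to F_1)$ is smooth of codimension $\rk(F_1)-1$ in $B_1$. The lemma follows from (\ref{transversal}).
\end{proof}

\begin{lem}
\label{swap}
Suppose that $F=F_0\oplus F_1\oplus\dots\oplus F_r$ is a sum of line bundles, and set $F':=F_0^{\vee}\oplus F_1\oplus\dots\oplus F_r$, so that $F\oplus F^{\vee}=F'\oplus F'^{\vee}$. Then
$$\lambda(F,\ell)+\lambda(F',\ell)=\prod_{i=1}^rc_1(F_i\otimes\ell^{-1}).$$
\end{lem}

\begin{proof}
In local coordinates, $Q(F)$ has equation $\sum_i x_i\xi_i=0$. The subscheme $\{x_1=\dots=x_r=0\}$ of $Q(F)$ is the reduced union of $\bP(F^{\vee})$ and $\bP(F'^{\vee})$. Its class is $\prod_{i=1}^r c_1(F_i(1))$. It remains to pull back by $\sigma$.
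\end{proof}

\subsection{Generation of Chow groups}
\label{parquadric}

\begin{thm}
\label{quadric}
The group $\CH_*(X)$ is generated by the classes $\pi_*f^*[\Lambda_r]$, where $\pi:A\to X$ is a tower and $f:A\to Q_r$ is a morphism.
\end{thm}

\begin{proof}
For a connected smooth projective variety $B$, let $\Gamma(B)\subset\CH_*(B)$ be the subgroup generated by the classes of this form. These subgroups are stable under push-forward along towers. We proceed in four steps.

\smallskip

\textit{Step 1. If $F$ is globally generated, then $\lambda(F,\ell)\in\Gamma(B)$.} If $F$ is trivial, then $\ell$ defines a morphism $f:B\to Q_r$, and $\lambda(F,\ell)=f^*[\Lambda_r]$. Lemma \ref{enlarge} reduces us to this case.

\smallskip

\textit{Step 2. The subring of $\CH^*(B)$ generated by divisors lies in $\Gamma(B)$.} Let $F_1,\dots,F_r$ be globally generated line bundles, with $r\geq 1$. Apply Lemma \ref{swap} with $F_0=\cO_B$ and $\ell=F_0^{\vee}$. As $\ell\to F'$ vanishes nowhere, $\lambda(F',\ell)=0$, hence $\prod_i c_1(F_i)=\lambda(F,\ell)$. This class is in $\Gamma(B)$ by Step 1. Every divisor class is a difference of two globally generated ones, so all nonempty products of divisors are in $\Gamma(B)$. So is $[B]$, which is the push-forward of a divisor on $B\times\bP^1$.

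\smallskip

\textit{Step 3. One has $\lambda(F,\ell)\in\Gamma(B)$ for all $F$ and $\ell$.} Choose a surjection $F_1\to F$, where $F_1$ is a direct sum of duals of very ample line bundles. By Lemma \ref{enlarge}, we may suppose that $F$ is a sum of line bundles and that $F^{\vee}$ is globally generated. Applying Lemma \ref{swap} to each summand in turn shows that $\lambda(F,\ell)$ and $\pm\lambda(F^{\vee},\ell)$ differ by a polynomial in divisors. We conclude by Steps 1 and 2.

\smallskip

\textit{Step 4.} Let $Z\subset X$ be an integral closed subvariety, and let $W\subset A$ be as in Theorem \ref{component}. Apply Proposition \ref{key} to it, with $M=\cO_A$. On $A'$, set $F:=\cO\oplus(L_1\otimes L^{-1})^{\oplus r}$. The sections
$$(a,y_1,\dots,y_r)\in H^0(A',F\otimes L)\quad\text{and}\quad(b,t_1,\dots,t_r)\in H^0(A',F^{\vee}\otimes L)$$
define a morphism $L^{-1}\to F\oplus F^{\vee}$. By Proposition \ref{key} (iii), its image is an isotropic line subbundle $\ell$, and $Z(\ell\to F)=W$. As $W$ is smooth of codimension $r$ in $A'$, we have $[W]=\lambda(F,\ell)$ by (\ref{transversal}). Step 3 shows that $[W]\in\Gamma(A')$. Pushing forward to $X$ gives $[Z]\in\Gamma(X)$.
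\end{proof}

\begin{rem}
\label{remKV}
Koll\'ar and Voisin ask whether every cycle is a combination of push-forwards of Chern classes by smooth proper morphisms \cite[Question 1.11]{KV}. Such combinations are stable under pull-back and under smooth proper push-forward \cite[\S 3.1]{KV}. By Theorem \ref{quadric}, the question is therefore equivalent to its particular case concerning the classes $[\Lambda_r]\in\CH^r(Q_r)$.
\end{rem}

\section{Moving smooth subvarieties}
\label{secmov}

In this section, we fix a morphism $v:V\to X$ from a smooth variety. We first move flat morphisms into general position with respect to $v$ (\S\ref{parpairs}), and then cut out subvarieties (\S\ref{pargeneral}).

\subsection{Flat pairs}
\label{parpairs}

A \textit{flat pair} of dimension $d$ over $X$ consists of a flat morphism $\phi:T\to X$, where $T$ is smooth, projective and equidimensional, and of a vector bundle $E$ of rank $\dim(T)-d$ on $T$. We denote it by $(T,E)$ and we set
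$$z(T,E):=\phi_*\ctop(E)\in\CH_d(X).$$
We say that $(T,E)$ is \textit{transverse} if $\phi$ is transverse to $v$, and that it is \textit{decomposable} if $E$ is a direct sum of line bundles.

Replacing $(T,E)$ with $(T\times\bP^1,E\oplus\cO(\pm1))$ multiplies $z(T,E)$ by $\pm 1$, and preserves transversality and decomposability. Using the sign $+$ to equalize dimensions, we can form disjoint unions of flat pairs. The classes of the transverse decomposable flat pairs thus form a subgroup of $\CH_d(X)$.

In this language, \cite[Theorem 1.6]{KV} reads as follows.

\begin{thm}[Koll\'ar--Voisin]
\label{KVflat}
Every cycle class on a smooth projective variety is the class of a decomposable flat pair.
\end{thm}

Theorem \ref{quadric} allows us to add transversality, in all dimensions.

\begin{prop}
\label{transversepairs}
Every $z\in\CH_d(X)$ is the class of a transverse decomposable flat pair.
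\end{prop}

\begin{proof}
By Theorem \ref{quadric}, we may suppose that $z=\pi_*f^*[\Lambda_r]$, for a tower $\pi:A\to X$ and a morphism $f:A\to Q_r$. By Theorem \ref{KVflat}, we can write $[\Lambda_r]=\psi_*\ctop(E')$ for a decomposable flat pair $(\psi:T'\to Q_r,E')$.

The variety $A\times_XV$ is smooth because $\pi$ is smooth. The split group $\SO_{2r+2}$ acts transitively on $Q_r$, fixes the class $[\Lambda_r]$, and has a Zariski-dense set of $k$-points. By Kleiman's transversality theorem \cite[Theorem 2]{Kleiman2}, after composing $\psi$ with a general element of this group, we may suppose that $\psi$ is transverse both to $f$ and to the composition $A\times_XV\to A\to Q_r$.

Set $T:=T'\times_{Q_r}A$ and let $E$ be the pull-back of $E'$. The variety $T$ is smooth. It is flat over $A$, hence over $X$. The fiber product $T\times_XV=T'\times_{Q_r}(A\times_XV)$ is smooth of the expected dimension, so $(T,E)$ is transverse. Finally, as $\psi$ is flat, the push-forward of $\ctop(E)$ to $A$ is $f^*\psi_*\ctop(E')=f^*[\Lambda_r]$ (see \cite[Theorem 6.2 and Proposition 6.6]{Fulton}). Hence $z(T,E)=z$.
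\end{proof}

\subsection{General sections}
\label{pargeneral}

We say that a vector bundle $E$ on $T$ \textit{separates pairs of points} if, over an algebraic closure of $k$, its global sections surject onto its sections over any subscheme of length at most $2$. This holds for sums of very ample line bundles, and for high enough ample twists of any vector bundle. The next lemma is essentially \cite[Proposition 2.1]{KV}.

\begin{lem}
\label{general}
Let $(T,E)$ be a transverse flat pair of dimension $d$ such that $E$ separates pairs of points. Let $W$ be the zero scheme of a general section of $E$. Then $W$ is smooth of dimension $d$ or empty, and $\phi|_W$ is transverse to $v$. If $2d<n$, then $\phi|_W$ is a closed embedding.
\end{lem}

\begin{proof}
The first two assertions follow from Bertini's theorem, applied on the smooth varieties $T$ and $T\times_XV$. For the last one, set $t:=\dim(T)$. We bound the dimension of the set of subschemes of length $2$ contained in fibers of $\phi$.

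By flatness, the reduced ones form a set of dimension at most $2t-n$. Let $T_i\subset T$ be the locus where $d\phi$ has rank $i$. In characteristic $0$, the image $\phi(T_i)$ has dimension at most $i$, so $\dim(T_i)\leq i+t-n$ by flatness. The nonreduced subschemes supported on $T_i$ thus form a set of dimension at most $(i+t-n)+(t-i-1)<2t-n$.

Each subscheme of length $2$ imposes $2(t-d)>2t-n$ conditions on sections of~$E$. Hence $W$ contains none of those we have counted, and the proper morphism $\phi|_W$ is a closed embedding.
\end{proof}

\begin{thm}
\label{moving}
If $2d<n$, the group $\CH_d(X)$ is generated by classes of smooth closed subvarieties of $X$ that are transverse to $v$.
\end{thm}

\begin{proof}
In Proposition \ref{transversepairs}, write the first Chern class of each summand of $E$ as a difference of very ample classes, and expand the product. We find that $\CH_d(X)$ is generated by the classes of transverse flat pairs $(T,E)$ with $E$ a sum of very ample line bundles. Lemma \ref{general} applies to each of them.
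\end{proof}

\section{Real loci}
\label{secreal}

From now on $k=\R$. We keep a morphism $v:V\to X$ from a smooth variety. After computing which bordism classes arise from flat pairs (\S\ref{parbordism}), we show that every submanifold in such a class is the zero set of a $\ci$ section (\S\S\ref{partopology}--\ref{parblowup}). We approximate this section in \S\ref{parapprox}.

Homology and cohomology have $\Z/2$ coefficients, unless otherwise specified. We let $H_*^{\alg}(X(\R))$ be the image of $\cl_{\R}$, and we denote by $\mu:MO_d(X(\R))\to H_d(X(\R))$ the map sending a bordism class to the image of the fundamental class. Recall that $\cl_{\R}$ is compatible with push-forwards and products, and that it sends the Chern classes of an algebraic vector bundle $E$ to the Stiefel--Whitney classes of the real vector bundle $E(\R)$ (see \cite{BH} and \cite[\S 1.6.2]{BW}).

We will repeatedly use the following remark. If $\cO(1)$ is very ample on $T$, with basis of sections $(u_i)$, then $w:=\sum_iu_i^2$ has no real zeros. It thus identifies $E(2m)(\R)$ with $E(\R)$. In addition, $E(2m)$ and $E$ have the same Chern classes modulo $2$.

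\subsection{The bordism class of a flat pair}
\label{parbordism}

Let $(T,E)$ be a flat pair of dimension $d$. Choose a $\ci$ section of $E(\R)$ which is transverse to the zero section. Its zero set is a compact $d$-dimensional manifold mapping to $X(\R)$, whose class
$$\beta(T,E)\in MO_d(X(\R))$$
does not depend on the section. Using a general algebraic section of $E(2m)$ for $m\gg0$ shows that $\beta(T,E)\in MO^{\alg}_d(X(\R))$ and that $\mu(\beta(T,E))=\cl_{\R}(z(T,E))$. This class is unchanged when $(T,E)$ is replaced with $(T\times\bP^1,E\oplus\cO(1))$, and it is additive in disjoint unions.

The argument below follows the description of $MO^{\alg}_*(X(\R))$ due to Ischebeck and Sch\"ulting \cite{IS}.

\begin{prop}
\label{realize}
Let $z\in\CH_d(X)$ and $\beta\in MO_d^{\alg}(X(\R))$ be such that $\cl_{\R}(z)=\mu(\beta)$. There is a transverse flat pair $(T,E)$ with $z(T,E)=z$ and $\beta(T,E)=\beta$.
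\end{prop}

\begin{proof}
By Proposition \ref{transversepairs} and additivity, we may suppose that $z=0$, hence that $\mu(\beta)=0$. Choose a homogeneous basis $(a_i)_{i\in I}$ of $H_*(X(\R))$ containing a basis $(a_i)_{i\in I'}$ of $H^{\alg}_*(X(\R))$. Lift each $a_i$ to a class $\beta_i\in MO_*(X(\R))$. For $i\in I'$, Proposition \ref{transversepairs} allows us to take $\beta_i=\beta(T_i,E_i)$ for a transverse flat pair $(T_i,E_i)$. By \cite[\S 17]{CF}, the $\beta_i$ form a basis of $MO_*(X(\R))$ over the bordism ring $MO_*$. Write $\beta=\sum_i\beta_im_i$ with $m_i\in MO_{d-\dim(a_i)}$. As $\mu(\beta)=0$, one has $m_i=0$ unless $\dim(a_i)<d$.

Each $m_i$ is the class of the real locus of a smooth projective variety $P_i$ of dimension $d-\dim(a_i)$ \cite[Lemma 1]{Milnor}. If $i\in I'$ and $m_i\neq0$, the transverse flat pair $(T_i\times P_i,E_i)$ has bordism class $\beta_im_i$. Its cycle class vanishes because $\dim(P_i)>0$. It is therefore enough to prove that $m_i=0$ for $i\notin I'$. After subtracting the terms we have just realized, we may suppose that $m_i=0$ for $i\in I'$.

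Assume that some $m_i$ is nonzero, and let $e$ be the largest value of $\dim(a_i)$ for such an index $i$. Let $\omega$ be a monomial of degree $d-e$ in the Stiefel--Whitney classes. For a compact $d$-dimensional manifold $N$ and a map $g:N\to X(\R)$, the class $g_*(\omega(N)\cap[N])\in H_e(X(\R))$ only depends on the bordism class of $g$. It belongs to $H_e^{\alg}(X(\R))$ if this bordism class is algebraic. Its value on $\beta_im_i$ is zero if $\dim(a_i)<e$. If $\dim(a_i)=e$, it is $\omega[m_i]\,a_i$, where $\omega[m_i]$ is the corresponding Stiefel--Whitney number of $m_i$. Consequently,
$$\sum_{i\notin I',\ \dim(a_i)=e}\omega[m_i]\,a_i\in H_e^{\alg}(X(\R)).$$
By our choice of basis, all these numbers $\omega[m_i]$ vanish. As $\omega$ is arbitrary, Thom's theorem \cite[Chapitre IV]{Thom} shows that $m_i=0$ whenever $\dim(a_i)=e$. This is a contradiction.
\end{proof}

\subsection{Modifying a zero set}
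\label{partopology}

The following lemma is a standard fact of normal bordism theory (see \cite{HQ} and \cite{Koschorke}). A \textit{stable isomorphism} of real vector bundles is an isomorphism after adding trivial bundles, possibly of different ranks. Recall that, between bundles of the same rank $>q+1$ on a $q$-dimensional complex, stable isomorphisms and isomorphisms are the same up to homotopy, also relative to a subcomplex.

\begin{lem}
\label{surgery}
Let $E$ be a real vector bundle of rank $p-d\geq d+3$ on a compact $p$-dimensional manifold $P$. Let $s$ be a section of $E$ transverse to the zero section, with zero set $M_1$. Let $C$ be a compact manifold with boundary $M_1\sqcup M_2$, and let $\kappa:C\to P$ be a $\ci$ map which restricts to the inclusion on $M_1$ and to an embedding on $M_2$. Assume that the stable isomorphism $TM_1\oplus E|_{M_1}\simeq TP|_{M_1}$ defined by $ds$ extends to a stable isomorphism $TC\oplus\kappa^*E\simeq\kappa^*TP$. Then $\kappa(M_2)$ is the zero set of a section of $E$ transverse to the zero section.
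\end{lem}

\begin{proof}
Since $p+1>2(d+1)$, we may deform $\kappa$, relative to the boundary, so that it lifts to a neat embedding $C\subset P\times[0,1]$ with $M_1$ over $0$ and $M_2$ over $1$. The normal bundle of $C$ is stably isomorphic to $E|_C$. As its rank is $>\dim(C)+1$, it is isomorphic to $E|_C$, by an isomorphism that extends $ds$. If $N$ is a small closed tubular neighbourhood of $C$, we can thus extend $s$ to a section of $E$ on $P_0:=(P\times\{0\})\cup N$ which vanishes exactly along $C$, and transversally.

The obstructions to extending it to $P\times[0,1]$ without creating new zeros lie in the cohomology groups with local coefficients
$$H^{q+1}\big(P\times[0,1],P_0;\pi_q(S^{p-d-1})\big)\simeq H^q\big(C,M_1;\pi_q(S^{p-d-1})\big).$$
These groups vanish for $q>d+1$ since $\dim(C)=d+1$, and for $q\leq d+1$ since $p-d-1\geq d+2$. Take a $\ci$ extension and restrict it to $P\times\{1\}$.
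\end{proof}

\subsection{A blow-up}
\label{parblowup}

For an arbitrary flat pair $(T,E)$, Lemma \ref{surgery} is of no use, because a bordism in $X(\R)$ has no reason to lift to $T(\R)$. We remedy this by changing the flat pair. The idea of blowing up a graph in order to produce a flat morphism is taken from \cite[Proposition 3.7]{KV}.

\begin{prop}
\label{blowup}
Let $(T_0,E_0)$ be a transverse flat pair of dimension $d$, and let $j:M\hookrightarrow X(\R)$ be a compact submanifold with $[j]=\beta(T_0,E_0)$. There exists a transverse flat pair $(\phi_1:T_1\to X,E_1)$ of dimension $d$ with the following properties.
\begin{enumerate}[(i)]
\item One has $z(T_1,E_1)=z(T_0,E_0)$ in $\CH_d(X)/2$.
\item Some $\ci$ section of $E_1(\R)$ is transverse to the zero section, and has a zero set which $\phi_1$ maps diffeomorphically onto $M$.
\end{enumerate}
\end{prop}

\begin{proof}
We may suppose that $T_0\neq\varnothing$, by taking the disjoint union with a flat pair whose bundle is trivial of positive rank. Set $t:=\dim(T_0)$, and let $\phi_0:T_0\to X$ be the structural morphism.

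\smallskip

\textit{Step 1. The construction.} Fix a very ample line bundle $\cO(1)$ on $T_0$, with basis of sections $(u_i)$. Choose an exact sequence of vector bundles
$$0\to T_{T_0}\to\cO(2m)^{\oplus a}\to B\to 0,$$
with $a\geq 2d+3$. Let $G$ be a globally generated twist of $E_0\oplus B$ by an even power of $\cO(1)$. Its rank is $\rho:=a-d\geq d+3$, and
\begin{equation}
\label{G}
G(\R)\oplus T_{T_0}(\R)\simeq E_0(\R)\text{ stably},\qquad c(G)\,c(T_{T_0})\equiv c(E_0)\pmod 2.
\end{equation}
Let $\Gr$ be the Grassmannian of rank $\rho$ quotients of $\R^{\rho+\rho'}$, with universal quotient~$\cQ$. Choose $\rho'\geq d+3$ large enough that there be a morphism $\gamma:T_0\to\Gr$ with $\gamma^*\cQ\simeq G$.

Let $\Sigma\subset\bP^{N+1}$ be the quadric $\{x_0^2=x_1^2+\dots+x_{N+1}^2\}$, with $N\geq 2t+\rho+2d+3$ large. Its real locus is the sphere $S^N$, whose tangent bundle is stably trivial. The formula $(\sum_iu_i^2)^2=\sum_{i,i'}(u_iu_{i'})^2$ defines an embedding $\sigma:T_0\hookrightarrow\Sigma$ with $\sigma^*\cO_{\Sigma}(1)=\cO(2)$. In particular, $\sigma^*c(T_{\Sigma})\equiv 1\pmod 2$.

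Embed $T_0$ in $A:=X\times\Gr\times\Sigma$ by $(\phi_0,\gamma,\sigma)$, with normal bundle $\cN$. Consider the vector bundle
$$F:=T_X\oplus T_{\Gr}\oplus\cQ\oplus\cO_A^{\oplus(N-\rho-d-1)}$$
on $A$. It has rank $\dim(A)-d-1$, and we fix a stable isomorphism
\begin{equation}
\label{F}
F(\R)\simeq T_A(\R)\oplus\cQ(\R).
\end{equation}
Let $T_1\to A$ be the blow-up of $T_0$, with exceptional divisor $D=\bP(\cN)$, and set
$$E_1:=\cO_{T_1}(D)\oplus F(-D).$$

As $T_0$ is flat over $X$, so is $D$. The fibers of $\phi_1:T_1\to X$ therefore all have dimension $\dim(A)-n$, and $\phi_1$ is flat. It is smooth outside $D$. It is transverse to $v$ along $D$, because $D\to T_0$ is smooth and $\phi_0$ is transverse to $v$. Hence $(T_1,E_1)$ is a transverse flat pair of dimension $d$.

\smallskip

\textit{Step 2. The cycle class.} The class $\ctop(E_1)$ is the push-forward of the top Chern class of $F\otimes\cO_{\bP(\cN)}(1)$ on $D$. By the definition of Segre classes \cite[\S 3.1]{Fulton}, the push-forward of the latter to $T_0$ is the component of codimension $t-d$ of
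$$c(F|_{T_0})\,c(\cN)^{-1}=c(G)\,c(T_{T_0})\,\sigma^*c(T_{\Sigma})^{-1}\equiv c(E_0)\pmod 2,$$
where we have used (\ref{G}). This proves (i).

\smallskip

\textit{Step 3. A first section.} Let $s_0$ be a section of $E_0(\R)$ transverse to the zero section, with zero set $M_0$. Since $\rk(\cN)>t$, we can write $\cN(\R)=\R\oplus\cN'$ as $\ci$ vector bundles on $T_0(\R)$. By (\ref{G}) and (\ref{F}), the bundles $F(\R)|_{T_0(\R)}$ and $\cN'\oplus E_0(\R)$ are stably isomorphic. They have the same rank, which is $>t+1$, so they are isomorphic.

On $D(\R)=\bP(\R\oplus\cN')$, let $y_0$ and $y'$ be the components of the tautological inclusion $\cO(-1)\to\R\oplus\cN'$. Then $(y',y_0s_0)$ is a section of $F(-D)(\R)$ over $D(\R)$. It vanishes, transversally, exactly on the copy of $M_0$ contained in the section $\{y'=0\}$ of $D(\R)\to T_0(\R)$. Extend it to a $\ci$ section $s'$ of $F(-D)(\R)$ on $T_1(\R)$, and let $\delta$ be the canonical section of $\cO(D)$. The section $(\delta,s')$ of $E_1(\R)$ is transverse to the zero section, with zero set $M_0$. In particular, $\beta(T_1,E_1)=\beta(T_0,E_0)=[j]$.

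The line bundle $\cO(D)(\R)$ is trivial on $M_0$, where $y_0$ does not vanish. It thus has a $\ci$ section $\psi$ on $T_1(\R)$ without zeros on $M_0$. For $\varepsilon>0$ small, $s:=(\delta-\varepsilon\psi,s')$ is transverse to the zero section. It has no zero on $D(\R)$, since such a zero would be a point of $M_0$ where $\psi$ vanishes. Its zero set $M_1$ is therefore contained in
$$U:=T_1(\R)\setminus D(\R)=A(\R)\setminus T_0(\R).$$

\smallskip

\textit{Step 4. Lifting a bordism.} As $\beta(T_1,E_1)=[j]$, there exist a compact manifold $C$ with boundary $M_1\sqcup M$ and a $\ci$ map $\kappa_X:C\to X(\R)$ that extends $\phi_1|_{M_1}$ and~$j$. We lift $\kappa_X$ to a map $\kappa:C\to U$ satisfying the hypotheses of Lemma \ref{surgery}.

On $U$, one has $E_1(\R)\simeq\R\oplus F(\R)$. In view of (\ref{F}), for any map $\kappa:C\to U$, giving a stable isomorphism $TC\oplus\kappa^*E_1(\R)\simeq\kappa^*TU$ amounts, up to homotopy, to giving a stable trivialization of $TC\oplus\kappa^*\cQ(\R)$. The same holds on $M_1$, where $ds$ provides such a trivialization. Choose a vector bundle $\eta$ of rank $\rho$ on $C$ and a stable trivialization of $TC\oplus\eta$. Comparing the two trivializations on $M_1$ gives a stable isomorphism $\cQ(\R)|_{M_1}\simeq\eta|_{M_1}$, which is induced by an isomorphism because $\rho\geq d+3$.

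The space of linear surjections $\R^{\rho+\rho'}\to\R^{\rho}$ is $(\rho'-1)$-connected. The resulting surjection $\R^{\rho+\rho'}\to\eta|_{M_1}$ therefore extends to a surjection onto $\eta$ on all of $C$. It defines a map $\kappa_{\Gr}:C\to\Gr(\R)$, which extends the projection $M_1\to\Gr(\R)$, and for which the stable trivialization given by $ds$ extends to $C$.

Finally, extend the projection $M_1\to\Sigma(\R)=S^N$ to a map $\kappa_{\Sigma}:C\to S^N$, and set $\kappa:=(\kappa_X,\kappa_{\Gr},\kappa_{\Sigma})$. The map $\kappa$ avoids $T_0(\R)$ near $M_1$. Since $N>t+d+1$, a small general perturbation of $\kappa_{\Sigma}$ away from $M_1$ ensures that $\kappa(C)\subset U$. As $\phi_1\circ\kappa|_M=j$, the map $\kappa|_M$ is an embedding. Lemma \ref{surgery}, applied with $P=T_1(\R)$, now proves~(ii).
\end{proof}

\subsection{Approximation}
\label{parapprox}

\begin{thm}
\label{real}
Assume that $2d<n$. Let $j:M\hookrightarrow X(\R)$ be a compact $d$-dimensional submanifold and let $z\in\CH_d(X)$. The following are equivalent.
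\begin{enumerate}[(i)]
\item One has $[j]\in MO_d^{\alg}(X(\R))$ and $\cl_{\R}(z)=j_*[M]$.
\item For every neighbourhood $\cU\subset\ci(M,X(\R))$ of $j$, there exist a smooth closed $d$-dimensional subvariety $Y\subset X$ transverse to $v$ and an embedding $j'\in\cU$ such that $j'(M)=Y(\R)$ and $[Y]=z$ in $\CH_d(X)/2$.
\end{enumerate}
\end{thm}

\begin{proof}
If $\cU$ is small enough, its elements are homotopic to $j$. So (ii) implies (i), whatever $v$ is.

Assume (i). Propositions \ref{realize} and \ref{blowup} give a transverse flat pair $(\phi:T\to X,E)$ with $z(T,E)=z$ modulo $2$, an embedding $\kappa:M\hookrightarrow T(\R)$ with $\phi\circ\kappa=j$, and a $\ci$ section $s$ of $E(\R)$ transverse to the zero section with zero set $\kappa(M)$.

Let $\cO(1)$ be very ample on $T$, and let $w$ be the sum of the squares of a basis of its sections. The open subset $\{w\neq 0\}$ of $T$ is affine and contains $T(\R)$. The bundle $E$ is generated on it by finitely many sections. By the Weierstrass approximation theorem, applied to the coefficients of $s$ with respect to these generators, $s$ is a $\ci$ limit of sections $s'/w^m$ with $s'\in H^0(T,E(2m))$. Multiplying $s'$ by a power of $w$, we may suppose that $E(2m)$ separates pairs of points. A dense Zariski-open subset of $H^0(T,E(2m))$ is dense for the Euclidean topology. After a small perturbation, we may thus suppose that Lemma \ref{general} applies to $W:=Z(s')$.

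Then $Y:=\phi(W)$ is smooth, isomorphic to $W$, and transverse to $v$. Its class is $z(T,E(2m))$, which equals $z$ modulo $2$. If $s'/w^m$ is close enough to $s$, the implicit function theorem shows that $W(\R)$ is the image of an embedding $\kappa'$ of $M$ which is as close as we wish to $\kappa$. Take $j':=\phi\circ\kappa'$.
\end{proof}

\begin{cor}
\label{kernel}
If $2d<n$, the kernel of $\cl_{\R}:\CH_d(X)\to H_d(X(\R),\Z/2)$ is generated by classes of smooth closed subvarieties of $X$ that have no real points and are transverse to $v$.
\end{cor}

\begin{proof}
Let $I$ be the subgroup generated by these classes; it is contained in the kernel. Theorem \ref{real} with $M=\varnothing$ shows that the kernel is contained in $I+2\,\CH_d(X)$. It remains to check that $2\,\CH_d(X)\subset I$.

As in the proof of Theorem \ref{moving}, it suffices to consider $2\,z(T,E)$, where $(T,E)$ is a transverse flat pair and $E=L_1\oplus\dots\oplus L_e$ is a sum of very ample line bundles. Note that $e\geq n-d\geq 1$. This class is $z(T,E')$ with $E':=L_1^{2}\oplus L_2\oplus\dots\oplus L_e$. The sections of $E'$ whose first component has no real zeros form a subset which is open for the Euclidean topology, and which is nonempty as one sees by using a sum of squares. It therefore contains a section to which Lemma \ref{general} applies. Hence $z(T,E')\in I$.
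\end{proof}

\end{document}
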